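\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\title{Reaping, splitting, and countable cofinality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E17, 03E35, 03E05, 05D10}
\keywords{reaping number, splitting, cardinal invariants, countable cofinality}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Obs}[Theorem]{Observation}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{ssclaim}{Claim}[Theorem]

\newcommand{\re}{{\upharpoonright}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\LLL}{\mathbf{L}}
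\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cube}{[\omega]^{\omega}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cov}{cov}

\begin{document}
\begin{abstract}
We show that the reaping number $\rr$ can be any uncountable cardinal. In
particular, $\rr=\aleph_\omega<\rr_\sigma$ is consistent relative to ZFC. This
answers Miller's question whether $\rr$ can have countable cofinality, and
Vojt\'a\v{s}'s question whether $\rr=\rr_\sigma$.
\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}
This paper is about the possible values of the reaping number. Let us fix the
terminology. A set $x\subset\omega$ \emph{splits} $a\in\cube$ if $a\cap x$ and
$a\setminus x$ are both infinite. A family $\R\subset\cube$ is \emph{reaping} if
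no one set splits all of its members. It is \emph{$\sigma$-reaping} if for any
countably many subsets of $\omega$, some member of $\R$ is split by none of them.
The least sizes of such families are $\rr$ and $\rr_\sigma$. They are the duals of
the splitting numbers $\mathfrak{s}$ and $\mathfrak{s}_\omega$. We have
$\aleph_1\leq\rr\leq\rr_\sigma\leq\cc$ and $\rr\leq\uu$, where $\uu$ is the least
size of a base of a free ultrafilter. See Blass~\cite{Bl} for these and the other
invariants that we mention.

Brendle and Raghavan~\cite{BR} studied several strengthenings of splitting which
allow countably many sets to be split at once. One of these is \emph{tail
splitting}: a sequence $\langle a_\alpha:\alpha<\kappa\rangle$ of regular length
has this property if each infinite set is split by all but boundedly many
$a_\alpha$. Such a sequence witnesses $\kappa\leq\rr$. On the reaping side, the
difference between one set and countably many is the subject of two old problems.
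Vojt\'a\v{s}~\cite{Vo} asked whether $\rr=\rr_\sigma$, and Miller~\cite{Mi} asked
whether $\rr$ can have countable cofinality; see also \cite{Br98} and
\cite[Section 3]{Bl}. The two are linked by the easy fact that
$\cf(\rr_\sigma)>\omega$.

Brendle~\cite{Br98} proved that
$\rr_\sigma\leq\max\{\cf([\rr]^{\omega}),\non(\mathcal{M})\}$. So in a model of
$\rr<\rr_\sigma$ with $\non(\mathcal{M})=\aleph_1$, the reaping number is at least
$\aleph_\omega$. Countable cofinality is known to be possible for
$\cov(\mathcal{N})$, by Shelah~\cite{Sh}, for $\mathfrak{a}$, by
Brendle~\cite{Br03}, and for the character of an ultrafilter, by Brendle and
Shelah~\cite{BS}. Those models are ccc extensions. We use a proper forcing that
keeps all of Cicho\'n's diagram at $\aleph_1$.

\begin{Theorem} \label{thm:main}
Assume $\V=\LLL$, and let $\mu$ be any uncountable cardinal. There is a proper
$\aleph_2$-c.c.\ poset which forces $\cof(\mathcal{N})=\aleph_1$, $\rr=\mu$, and
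$\cc=\mu^{\aleph_0}$.
\end{Theorem}

Taking $\mu=\aleph_\omega$ gives $\rr=\aleph_\omega<\rr_\sigma$ and settles both
problems. The poset adds reals $J_\alpha$, $\alpha<\mu$, such that every infinite
set in the extension is split by all but at most $\aleph_1$ of them. This gives
$\rr\geq\mu$. Every real of the extension depends on countably many coordinates,
and when $\cf(\mu)=\omega$ there are more than $\mu$ countable sets of coordinates
to consider. The main work is to show that the sets which depend on
\emph{finitely} many coordinates already form a reaping family.

In Section~\ref{sec:closed} we derive a notion of closed subset of $\mu$ from a
Kurepa family, and we decompose each countable set in a way that respects the
closed sets. In Section~\ref{sec:partition} we prove a partition theorem for these
decompositions. It is in the tradition of Halpern and L\"auchli~\cite{HL} and
Laver~\cite{La}. The poset is defined in Section~\ref{sec:poset}. It is a variant
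of the countable support product of Silver forcing, and its basic properties are
proved along the lines of Baumgartner's treatment of products of Sacks
forcing~\cite{Ba}. Conditions in which some coordinates depend on others also
occur in Kanovei's generalized Sacks iterations~\cite{Ka}. In
Section~\ref{sec:main} we prove Theorem~\ref{thm:main} and draw some consequences,
and Section~\ref{sec:problems} lists some questions.

\section{Closed sets and regions} \label{sec:closed}
In this section we set up the combinatorics of the index set.

\begin{Def}
A family $\mathcal{K}$ of countable subsets of $\mu$ is a \emph{cofinal Kurepa
family} if for every countable $X\subset\mu$, some member of $\mathcal{K}$
contains $X$, and $\{K\cap X:K\in\mathcal{K}\}$ is countable.
\end{Def}

If $\V=\LLL$, then every cardinal carries a cofinal Kurepa family; see
Todorcevic~\cite[Section 7.6]{To}. This also follows from the theorem of
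Juh\'asz, Nagy, and Weiss~\cite{JNW} that in $\LLL$ there are arbitrarily large
locally countable, locally compact Hausdorff spaces in which countable sets have
compact closures. The compact open sets of such a space form a cofinal Kurepa
family, and one can take their traces on a subset of size $\mu$.

From now on $\mu$ is uncountable, and we assume only $\CH$ and that
$\{K_\xi:\xi<\nu\}$ is a cofinal Kurepa family on $\mu$.

\begin{Def}
For a countably infinite $E\subset\mu$, let $\xi(E)$ be the least $\xi$ such that
$E\cap K_\xi$ is infinite. A set $N\subset\mu$ is \emph{closed} if
$K_{\xi(E)}\subset N$ for every countably infinite $E\subset N$.
\end{Def}

The union of an increasing chain of closed sets of uncountable cofinality is
closed. By $\CH$, every subset of $\mu$ of size at most $\aleph_1$ is contained in
a closed set of size at most $\aleph_1$.

Define the \emph{rank} $\rho(Z)$ of a non-empty countable $Z\subset\mu$ as follows.
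Singletons have rank $0$. Otherwise $\rho(Z)=\xi+1$, where $\xi$ is least with
$Z\subset K_\xi$.

\begin{Lemma} \label{lem:pieces}
Let $Z\subset\mu$ be countable with at least two elements. Then $Z$ has a finite
or countable partition into non-empty sets $Z^0,Z^1,\dotsc$ of smaller rank such
that every closed set either contains $Z$ or meets only finitely many $Z^i$.
\end{Lemma}
\begin{proof}
Let $\rho(Z)=\xi+1$. There are countably many sets of the form $Z\cap K_\eta$ with
$\eta<\xi$. List these and the singletons of $Z$ as $T_0,T_1,\dotsc$, and let the
$Z^i$ be the non-empty sets among the $T_j\setminus\bigcup_{l<j}T_l$. They have
rank at most $\xi$. Suppose that a closed set $N$ meets infinitely many $Z^i$.
Choose an infinite $E\subset N\cap Z$ with at most one point in each $Z^i$. Then
$E\cap K_\eta$ is finite for all $\eta<\xi$, while $E\subset K_\xi$. So
$\xi(E)=\xi$ and $Z\subset K_\xi\subset N$.
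\end{proof}

Fix such a partition for every $Z$, and call the $Z^i$ the \emph{pieces} of $Z$.
The \emph{regions} of a non-empty countable set $X$ are $X$ itself, its pieces,
their pieces, and so on. They form a countable tree under inclusion. Since ranks
decrease, every singleton contained in $X$ is a region of $X$.

\begin{Cor} \label{cor:traces}
If $X\subset\mu$ is countable and non-empty and $N$ is closed, then $N\cap X$ is a
finite union of regions of $X$. In particular, the closed sets have only countably
many traces on $X$.
\end{Cor}
\begin{proof}
Use induction on $\rho(X)$ and Lemma~\ref{lem:pieces}.
\end{proof}

\section{A partition theorem} \label{sec:partition}
The aim of this section is Theorem~\ref{thm:partition}. It says that for any
$2$-coloring of $\omega^X$, once finitely many coordinates have been fixed,
finitely many finite functions can be completed to points of one color, and each
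of finitely many regions can be completed without looking outside it.

Throughout the section, $s$ is a finite partial function from $\mu$ to $\omega$,
and $n,m\geq1$. A tuple of functions with disjoint domains is identified with its
union. When we refer to the pieces $Z^i$, $i<n$, those which do not exist are to
be omitted.

\begin{Def}
By recursion on $\rho(Z)$ we define when $A\subset\omega^Z$ is
\emph{$(n,s)$-large}.
\begin{enumerate}
\item Let $Z=\{\alpha\}$. If $\alpha\in\dom(s)$, then $A$ must contain the function
with value $s(\alpha)$. Otherwise $A$ must contain all functions with value less
than $n$.
\item If $Z$ is not a singleton, there must be $(n,s)$-large sets
$A_i\subset\omega^{Z^i}$, $i<n$, such that each element of $\prod_{i<n}A_i$ has an
extension in $A$. We say that the $A_i$ \emph{witness} this.
\end{enumerate}
If $Z_1,\dotsc,Z_r$ are pairwise disjoint, a \emph{box} for
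$\langle Z_1,\dotsc,Z_r\rangle$ is a product $A_1\times\dotsb\times A_r$ with
$A_j\subset\omega^{Z_j}$. It is $(n,s)$-large if every factor is.
\end{Def}

The following facts are immediate by induction. The whole space $\omega^Z$ is
$(n,s)$-large, and $(n,s)$-large sets are non-empty. Supersets of $(n,s)$-large
sets are $(n,s)$-large, and so are $(n+1,s)$-large sets. Only $s\re Z$ matters in
the definition.

The next lemma passes from one good point in every large box to a large box of
good points. Repeatedly shrinking some factors while working on another is the
device of Halpern and L\"auchli~\cite{HL}. To carry it through a transfinite
induction, we let the statement include an arbitrary parameter that may be shrunk.

\begin{Lemma} \label{lem:shrink}
Let $Z_1,\dotsc,Z_r$ be pairwise disjoint non-empty countable subsets of $\mu$ with
union $Y$. Let $\langle\SSS,\leq\rangle$ be a preorder with subsets
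$\SSS_1\supset\SSS_2\supset\dotsb$. Let $G\subset\omega^Y\times\SSS$ be a relation
such that $G(x,S)$ and $S'\leq S$ imply $G(x,S')$. Assume:
\begin{enumerate}
\item[(H)] For all $s$ and $n$ there is $m$ such that for every $(m,s)$-large box
$A$ and every $S\in\SSS_m$, there are $x\in A$ and $S'\leq S$ in $\SSS_n$ with
$G(x,S')$.
\end{enumerate}
Then:
\begin{enumerate}
\item[(C)] For all $s$ and $n$ there is $m$ such that for every $(m,s)$-large box
$A$ and every $S\in\SSS_m$, there are an $(n,s)$-large box $A'\subset A$ and
$S'\leq S$ in $\SSS_n$ with $G(x,S')$ for all $x\in A'$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In both statements $m$ may be increased at will. We use induction on the natural
sum of the ordinals $\omega^{\rho(Z_j)}$, for all $\SSS$ and $G$ simultaneously.
This sum decreases when a set is deleted from the sequence, or is replaced by
finitely many of its pieces. If $r=0$, the only box is $\{\emptyset\}$, and (C) is
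the same as (H). So let $r\geq1$, and put $Z=Z_1$ and
$Q=\langle Z_2,\dotsc,Z_r\rangle$.

\smallskip
\emph{Case 1.} $Z=\{\alpha\}$. For $v\in\omega$, let $G_v(y,S)$ mean
$G(\{(\alpha,v)\}\cup y,S)$. Applying (H) to functions $s$ with $s(\alpha)=v$, we
see that $G_v$ satisfies (H) for $Q$. So it satisfies (C) for $Q$.

Fix $s$ and $n$. Let $v_1,\dotsc,v_l$ be the values that an $(n,s)$-large subset of
$\omega^Z$ is required to have. Put $m_0=n$, and let $m_j\geq m_{j-1}$ be given by
(C) for $G_{v_j}$, $s$, and $m_{j-1}$. Suppose that $A\times B$ is an
$(m_l,s)$-large box, where $B$ is a box for $Q$, and that $S\in\SSS_{m_l}$. Shrink
$B$ and $S$ by applying (C) to $G_{v_l},\dotsc,G_{v_1}$ in turn. We end with an
$(n,s)$-large box $B'\subset B$ and $S'\leq S$ in $\SSS_n$ such that
$G_{v_j}(y,S')$ for all $j$ and all $y\in B'$. As $A$ has all the values $v_j$,
this proves (C).

\smallskip
\emph{Case 2.} $Z$ is not a singleton. We first make the factor for $Z$ large at
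the price of reducing the box for $Q$ to a point.

\begin{ssclaim} \label{cl:point}
For all $s$ and $n$ there is $m$ with the following property. If
$A\subset\omega^Z$ and a box $B$ for $Q$ are $(m,s)$-large, and $S\in\SSS_m$, then
there are $y\in B$ and $S'\leq S$ in $\SSS_n$ such that
$\{x\in A:G(x\cup y,S')\}$ is $(n,s)$-large.
\end{ssclaim}
\begin{proof}
Fix $s$ and $n$, and put $W=\bigcup_{i<n}Z^i$. Let $\TT$ consist of all
$T=(l,A,\bar A,S)$ such that $l\geq n$, $S\in\SSS$, and
$\bar A=\langle A_i:i<l\rangle$ witnesses that $A\subset\omega^Z$ is $(l,s)$-large.
To go down in $\TT$ is to decrease $S$ and keep the other entries. Put $T$ in
$\TT_k$ if $l\geq k$ and $S\in\SSS_k$. For $w\in\omega^W$ and
$y\in\omega^{Y\setminus Z}$, let $G'(w\cup y,T)$ mean that
\[
w\notin\prod_{i<n}A_i\quad\text{or}\quad
\exists x\in A\,\bigl[w\subset x\wedge G(x\cup y,S)\bigr].
\]
This relation is preserved when $T$ decreases.

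We check that $G'$ satisfies (H) for
$\langle Z^0,\dotsc,Z^{n-1},Z_2,\dotsc,Z_r\rangle$. Let $s'$ and $n'$ be given. Let
$s''$ be the union of $s\re(Z\setminus W)$ and the restriction of $s'$ to the
complement of $Z\setminus W$. Take $m\geq n,n'$ as in (H) for $G$, $s''$, and $n'$.
Suppose that $\prod_{i<n}A'_i\times B$ is an $(m,s')$-large box and that
$T=(l,A,\bar A,S)\in\TT_m$. If some $w\in\prod_{i<n}A'_i$ is not in
$\prod_{i<n}A_i$, then $G'(w\cup y,T)$ holds for any $y\in B$. Otherwise the sets
$A'_0,\dotsc,A'_{n-1},A_n,\dotsc,A_{m-1}$ witness that
\[
A''=\Bigl\{x\in A:x\re W\in\prod_{i<n}A'_i\Bigr\}
\]
is $(m,s'')$-large. So there are $x\in A''$, $y\in B$, and $S'\leq S$ in
$\SSS_{n'}$ with $G(x\cup y,S')$. Then $T'=(l,A,\bar A,S')$ is in $\TT_{n'}$, and
$G'((x\re W)\cup y,T')$ holds.

By the induction hypothesis, $G'$ satisfies (C). Let $m\geq n$ be given by (C) for
$s$ and $n$. Let $A$, $B$, and $S$ be as in the claim, and let $\bar A$ witness
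that $A$ is $(m,s)$-large. Apply (C) to the box $\prod_{i<n}A_i\times B$ and to
$(m,A,\bar A,S)$. We get an $(n,s)$-large subbox $\prod_{i<n}A'_i\times B'$ and
$S'\leq S$ in $\SSS_n$ such that, for any $y\in B'$, every $w\in\prod_{i<n}A'_i$
extends to some $x\in A$ with $G(x\cup y,S')$. Any $y\in B'$ is as required.
\end{proof}

Now fix $s$. This time let $\TT$ consist of the pairs $(A,S)$ with
$A\subset\omega^Z$ and $S\in\SSS$, ordered by $(A',S')\leq(A,S)$ iff $A'\subset A$
and $S'\leq S$. Put $(A,S)$ in $\TT_k$ if $A$ is $(k,s)$-large and $S\in\SSS_k$.
Let $G''(y,(A,S))$ mean that $G(x\cup y,S)$ for all $x\in A$. This is preserved
when $(A,S)$ decreases. Moreover $G''$ satisfies (H) for $Q$: given $s'$, apply
Claim~\ref{cl:point} to the union of $s\re Z$ and $s'\re(Y\setminus Z)$. By the
induction hypothesis, $G''$ satisfies (C) for $Q$. The instance of this for $s$ is
exactly (C) for $G$ and $s$.
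\end{proof}

\begin{Theorem} \label{thm:partition}
Let $X\subset\mu$ be countable and non-empty, and let $c:\omega^X\to2$ be any
function. There are $i<2$, a finite $F_0\subset X$, and $s\in\omega^{F_0}$ with the
following property. Suppose that $F_0\subset F\subset X$ is finite, that
$H\subset\omega^F$ is a finite set of extensions of $s$, and that $\ZZ$ is a finite
set of regions of $X$. Then there is $z:H\to\omega^X$ such that for all
$h,h'\in H$:
\begin{enumerate}
\item $h\subset z(h)$ and $c(z(h))=i$;
\item if $Z\in\ZZ$ and $h\re Z=h'\re Z$, then $z(h)\re Z=z(h')\re Z$.
\end{enumerate}
\end{Theorem}
\begin{proof}
First we find $i$ and $s$ such that $c^{-1}(i)$ is $(n,s)$-large for all $n$.
Suppose that no $s$ works for $i=1$. Then for each $s$ there is $m$ such that every
$(m,s)$-large subset of $\omega^X$ has a point of color $0$. Apply
Lemma~\ref{lem:shrink} with $r=1$, with a one-element $\SSS=\SSS_k$, and with
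$G(x,S)$ meaning $c(x)=0$. It follows that $i=0$ and $s=\emptyset$ work. In either
case we may assume that $F_0=\dom(s)\subset X$.

Let $F$, $H$, and $\ZZ$ be given. Call a region \emph{$n$-visible} if it can be
reached from $X$ by repeatedly passing to one of the first $n$ pieces. Choose $n$
above all values of members of $H$, and so large that the members of $\ZZ$ and the
singletons contained in $F$ are $n$-visible. We show by induction on rank that for
every $n$-visible $Z$ and every $(n,s)$-large $A\subset\omega^Z$, one can assign to
each $h\re Z$, $h\in H$, an extension in $A$, in such a way that the restriction of
this extension to any $n$-visible $Z'\subset Z$ is determined by $h\re Z'$. The
case $Z=X$, $A=c^{-1}(i)$ is the theorem.

If $Z=\{\alpha\}$ with $\alpha\in F$, then $h\re Z\in A$ already. If $Z=\{\alpha\}$
with $\alpha\notin F$, use one fixed element of $A$. Otherwise let
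$\langle A_j:j<n\rangle$ witness that $A$ is $(n,s)$-large. The set $F\cap Z$ lies
in $\bigcup_{j<n}Z^j$, and each $n$-visible proper subregion of $Z$ lies in one
$Z^j$ with $j<n$. Extend each $h\re Z^j$ to an element of $A_j$ by the induction
hypothesis, and extend the union of these to an element of $A$ chosen as a function
of $h\re Z$.
\end{proof}

\section{The poset} \label{sec:poset}
We begin with some informal remarks. The generic object will be a function
$g:\mu\times\omega\to2$, and we put
\[
J_\alpha=\Bigl\{k\in\omega:\sum_{l\leq k}g(\alpha,l)\text{ is odd}\Bigr\}.
\]
This is the usual way to get a splitting real from a Silver real: changing one bit
in row $\alpha$ changes $J_\alpha$ from that point on. In the ordinary product, a
sum modulo $2$ of more and more of the $J_\alpha$ is sensitive to infinitely many
rows in the same way, and so it splits the sets that depend on finitely many rows.
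To deal with such reals, we let a finite part of each row depend on other rows. A
row that has not been used yet can then cancel the effect of the earlier ones.
Unrestricted dependence would collapse cardinals, and the closed sets serve to
limit it.

Elements of $\mu\times\omega$ are called \emph{positions}. For $Y\subset\mu$ we
write $\bar Y=Y\times\omega$. The set $\{\alpha\}\times\omega$ is \emph{row
$\alpha$}.

\begin{Def} \label{def:poset}
A \emph{precondition} $p$ consists of
\begin{enumerate}
\item a countable set $X_p\subset\mu$;
\item a set $A_p\subset\bar X_p$ of \emph{free} positions, with infinitely many in
row $\alpha$ for each $\alpha\in X_p$;
\item a continuous $f_p:2^{A_p}\to2^{\bar X_p}$ such that $x\subset f_p(x)$ for all
$x$.
\end{enumerate}
For $u\in\bar X_p$, let $d_p(u)$ be the least set $B\subset A_p$ such that
$f_p(x)(u)$ is determined by $x\re B$. By continuity and compactness, it exists and
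is finite. For other positions put $d_p(u)=\emptyset$, and for a set $U$ of
positions put $d_p(U)=\bigcup_{u\in U}d_p(u)$. We call $p$ a \emph{condition} if
\begin{enumerate}
\item[(4)] $e_p(\alpha)=d_p\bigl((\{\alpha\}\times\omega)\setminus A_p\bigr)$ is
finite for every $\alpha<\mu$;
\item[(5)] $e^*_p(N)=d_p(\bar N)\setminus\bar N$ is finite for every closed $N$.
\end{enumerate}
For preconditions, $q\leq p$ means that $X_q\supset X_p$, that
$A_q\cap\bar X_p\subset A_p$, and that
$f_q(x)\re\bar X_p=f_p(f_q(x)\re A_p)$ for all $x\in2^{A_q}$. The poset of
conditions is $\PP$.
\end{Def}

A condition can be extended by adding a row all of whose positions are free. It can
also be extended by \emph{freezing}: if $B\subset A_p$ is finite and
$\sigma\in2^B$, then $p|\sigma$ has free positions $A_p\setminus B$, and
$f_{p|\sigma}(x)=f_p(\sigma\cup x)$. Freezing removes $B$ from all the sets
$d_p(u)$, $e_p(\alpha)$, and $e^*_p(N)$, and adds nothing to them. The conditions
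$p|\sigma$, $\sigma\in2^B$, are predense below $p$. For each position $u$, densely
many $p$ have $u\in\bar X_p$ and $d_p(u)=\emptyset$, and so give $u$ a constant
value. This defines the generic function $g$. Each $p$ forces that
$\dot g\re\bar X_p=f_p(\dot g\re A_p)$.

\begin{Lemma} \label{lem:compose}
Let $p$ be a condition and let $q\leq p$ be a precondition. Put
$U=A_p\cup(\bar X_q\setminus\bar X_p)$. Suppose that the sets
\[
d_q\bigl((U\cap(\{\alpha\}\times\omega))\setminus A_q\bigr)
\quad\text{and}\quad d_q(U\cap\bar N)\setminus\bar N
\]
are finite for all $\alpha$ and all closed $N$. Then $q$ is a condition.
\end{Lemma}
\begin{proof}
For $u\in\bar X_p\setminus A_p$ we have $d_q(u)\subset d_q(d_p(u))$. If $u$ is in
row $\alpha$, then $d_p(u)\subset e_p(\alpha)$. If $u\in\bar N$, then
$d_p(u)\subset(U\cap\bar N)\cup e^*_p(N)$. So $e_q(\alpha)$ and $e^*_q(N)$ exceed
the displayed sets by at most the finite sets $d_q(e_p(\alpha))$ and
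$d_q(e^*_p(N))$.
\end{proof}

\begin{Lemma} \label{lem:step}
Let $p\in\PP$, let $B\subset A_p$ be finite, and let $\D\subset\PP$ be dense open.
There is $q\leq p$ in $\PP$ such that
\begin{enumerate}
\item $B\subset A_q$, and $d_q(u)\cap B\subset d_p(u)$ for every position $u$;
\item $q|\sigma\in\D$ for every $\sigma\in2^B$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since (1) is transitive and $\D$ is open, it is enough to take care of one
$\sigma$. Choose $r\leq p|\sigma$ in $\D$. Put $X_q=X_r$ and $A_q=A_r\cup B$. For
$\tau\in2^B$ and $x\in2^{A_r}$, let $f_q(\tau\cup x)$ agree with $f_r(x)$ outside
$\bar X_p$, and let it be
\[
f_p\bigl(\tau\cup f_r(x)\re(A_p\setminus B)\bigr)
\]
on $\bar X_p$. Then $q\leq p$, $q|\sigma=r$, and (1) holds. With $U$ as in
Lemma~\ref{lem:compose}, $d_q(u)=d_r(u)$ for $u\in U\setminus B$. So $q$ is a
condition.
\end{proof}

\begin{Lemma} \label{lem:fusion}
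Let $M$ be a countable elementary submodel of a large $H(\chi)$ with
$\mu,\PP\in M$. Let $p\in\PP\cap M$, and for each $n$ let $\D_n\in M$ be dense open
in $\PP$. There are $q\leq p$ in $\PP$ and sets $B_n\subset A_q$ of size $n$ such
that $q|\sigma$ extends a member of $\D_n\cap M$ for all $n$ and all
$\sigma\in2^{B_n}$.
\end{Lemma}
\begin{proof}
Put $X=M\cap\mu$. Enumerate $\bar X$ as $\{u_n:n\in\omega\}$, and let $\alpha_n$ be
the row of $u_n$. Each $\alpha\in X$ is $\alpha_n$ for infinitely many $n$. By
Corollary~\ref{cor:traces}, choose closed sets $N_n$ such that every closed set has
the same trace on $X$ as some $N_n$. For a condition $r$, write
\[
E_i(r)=d_r(u_i)\cup e_r(\alpha_i)\cup e^*_r(N_i).
\]
We build conditions $p=p_0\geq p_1\geq\dotsb$ in $M$ and sets
$\emptyset=B_0\subset B_1\subset\dotsb$ with $B_n\subset A_{p_n}$, so that
\begin{equation} \tag{$*$}
\alpha_i\in X_{p_n}\quad\text{and}\quad E_i(p_n)\subset B_i\qquad\text{for all }i<n.
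\end{equation}

Given $p_n$ and $B_n$, add row $\alpha_n$ if it is missing. Then apply
Lemma~\ref{lem:step} in $M$, with $B_n$ and $\D_n$, to get $r$. For $i<n$, clause
(1) of that lemma gives $E_i(r)\cap B_n\subset E_i(p_n)\subset B_i$. Here we use
that a position $u$ which is free in $p_n$ but not in $r$ has
$d_{p_n}(u)=\{u\}$ and $u\notin B_n$. Obtain $p_{n+1}$ from $r$ by freezing the
finite set $\bigcup_{i\leq n}E_i(r)\setminus B_n$. Then $p_{n+1}\in M$, $(*)$ holds
for $n+1$, and $p_{n+1}|\sigma\in\D_n$ for all $\sigma\in2^{B_n}$. Obtain
$B_{n+1}$ by adding to $B_n$ a new free position of $p_{n+1}$ in row $\alpha_n$.

Put $X_q=X$ and $A_q=\bigcup_nB_n$. By $(*)$, the value of $f_{p_n}(x)$ at $u_i$ is
the same function of $x\re B_i$ for all $n>i$. Use this function to define
$f_q(x)(u_i)$. Then $q$ is a precondition below every $p_n$. For each $u\in\bar X$
and all large $n$, we have $d_q(u)=d_{p_n}(u)$, and $u$ is free in $q$ iff it is
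free in $p_n$. Hence $e_q(\alpha_i)\cup e^*_q(N_i)\subset B_i$. As $e^*_q(N)$
depends only on $N\cap X$, it follows that $q$ is a condition. Finally,
$q|\sigma\leq p_{n+1}|\sigma\in\D_n\cap M$ for $\sigma\in2^{B_n}$.
\end{proof}

Let $\dot y$ be a name for a subset of $\omega$. Say that $p$ \emph{reads} $\dot y$
if there are continuous functions $c_k:2^{A_p}\to2$, $k\in\omega$, such that $p$
forces $\dot y=\{k:c_k(\dot g\re A_p)=1\}$.

\begin{Cor} \label{cor:proper}
$\PP$ is proper and has the Sacks property. Every name for a subset of $\omega$ is
read by densely many conditions.
\end{Cor}
\begin{proof}
Apply Lemma~\ref{lem:fusion}. For properness, let the $\D_n$ list all dense open
sets in $M$. For the other two statements, let $\D_n$ consist of the conditions
that decide the $n$-th value of the given name.
\end{proof}

\begin{Lemma} \label{lem:cc}
$\PP$ is $\aleph_2$-c.c.
\end{Lemma}
\begin{proof}
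Let $p_i\in\PP$ for $i<\omega_2$. Choose an increasing sequence
$\langle N_i:i<\omega_2\rangle$ of closed sets of size at most $\aleph_1$ such that
$X_{p_i}\subset N_{i+1}$, and $N_i=\bigcup_{j<i}N_j$ whenever $\cf(i)=\omega_1$. By
freezing, we may assume that $e^*_{p_i}(N_i)=\emptyset$. Put
$R_i=X_{p_i}\cap N_i$. Then $f_{p_i}(x)\re\bar R_i$ is a continuous function of
$x\re(A_{p_i}\cap\bar R_i)$.

By Fodor's lemma and $\CH$, there are $i<j$ such that $R_i=R_j=R$, such that
$A_{p_i}\cap\bar R=A_{p_j}\cap\bar R$, and such that the two continuous functions
coincide. Since $X_{p_i}\subset N_j$, we have $X_{p_i}\cap X_{p_j}=R$. Define $q$ by
$X_q=X_{p_i}\cup X_{p_j}$, $A_q=A_{p_i}\cup A_{p_j}$, and
\[
f_q(x)=f_{p_i}(x\re A_{p_i})\cup f_{p_j}(x\re A_{p_j}).
\]
Then $d_q(u)=d_{p_i}(u)\cup d_{p_j}(u)$ for all $u$. So $q$ is a condition, and it
extends $p_i$ and $p_j$.
\end{proof}

\section{Consistency of $\rr=\aleph_\omega<\rr_\sigma$} \label{sec:main}
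In this section we compute $\rr$ in the extension by $\PP$. The lower bound comes
directly from clauses (4) and (5) of Definition~\ref{def:poset}.

\begin{Lemma} \label{lem:split}
Suppose that $p$ reads $\dot y$ and forces it to be infinite. If $N\supset X_p$ is
closed and $\alpha\in\mu\setminus N$, then $p$ forces that $\dot J_\alpha$ splits
$\dot y$.
\end{Lemma}
\begin{proof}
Let the $c_k$ witness that $p$ reads $\dot y$. Fix $q\leq p$ with $\alpha\in X_q$,
and fix $n\in\omega$. Choose a free position $v=(\alpha,l)$ of $q$ outside
$e_q(\alpha)\cup e^*_q(N)$. Since $q$ forces $\dot y$ to be infinite, there are
$k>\max\{n,l\}$ and $x\in2^{A_q}$ with $c_k(f_q(x)\re A_p)=1$. Let $x'$ differ from
$x$ exactly at $v$. Then $f_q(x)$ and $f_q(x')$ agree on $\bar X_p$, and in row
$\alpha$ they differ exactly at $v$. By continuity, we may freeze $q$ according to
a large finite part of $x$, or of $x'$, so that one of the two resulting conditions
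forces $k\in\dot y\cap\dot J_\alpha$ and the other forces
$k\in\dot y\setminus\dot J_\alpha$.
\end{proof}

The upper bound is where the partition theorem is used.

\begin{Lemma} \label{lem:reap}
Let $p\in\PP$, and let $\dot y$ be a name for a subset of $\omega$. There are
$q\leq p$, a finite $F_0\subset\mu$, and a continuous $\Psi:2^{\bar F_0}\to\cube$
such that $q$ forces that $\Psi(\dot g\re\bar F_0)$ is either contained in $\dot y$
or disjoint from it.
\end{Lemma}
\begin{proof}
We may assume that $X=X_p$ is non-empty and that $p$ reads $\dot y$ by means of
functions $c_k$. Put $\Omega=2^{A_p}$, a compact group under addition modulo $2$.
We identify subsets of $A_p$ with elements of $\Omega$. In this proof all positions
are in $A_p$, and for $Y\subset X$ we write $x\re Y$ for the restriction of $x$ to
the rows in $Y$.

Let $F_0\subset X$ be finite and let $i<2$. Call $a\in\Omega$
\emph{$(F_0,i)$-good} if the following holds. Whenever $F_0\subset F\subset X$ is
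finite, $H$ is a finite family of finite sets of positions in the rows of
$F\setminus F_0$, and $\ZZ$ is a finite set of regions of $X$, there is
$z:H\to\Omega$ such that
\begin{enumerate}
\item[(a)] $z(h)\re F=(a+h)\re F$ for all $h\in H$;
\item[(b)] if $Z\in\ZZ$ and $h\re Z=h'\re Z$, then $z(h)\re Z=z(h')\re Z$;
\item[(c)] there are infinitely many $k$ such that $c_k(z(h))=i$ for all $h\in H$.
\end{enumerate}

\begin{ssclaim}
For some $F_0$ and $i$, the $(F_0,i)$-good points are dense in a non-empty open
subset of $\Omega$.
\end{ssclaim}
\begin{proof}
Fix a free ultrafilter $\U$ on $\omega$. For $\alpha\in X$, enumerate the finite
sets of positions in row $\alpha$ without repetition as $w_{\alpha,j}$,
$j\in\omega$. For a partial function $x$ from $X$ to $\omega$, put
$w_x=\bigcup_{\alpha\in\dom(x)}w_{\alpha,x(\alpha)}$.

Given $a\in\Omega$, color $x\in\omega^X$ by the $\U$-limit of
$\langle c_k(a+w_x):k\in\omega\rangle$. Let $i$, $F_0$, and $s$ be given by
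Theorem~\ref{thm:partition}. Then $a+w_s$ is $(F_0,i)$-good. Indeed, given $F$,
$H$, and $\ZZ$, code $h\in H$ by the function $\tilde h\in\omega^F$ with
$w_{\tilde h}=w_s\cup h$. This function extends $s$. Let $\tilde z$ be the map that
the theorem provides for these codes and $\ZZ$, and put
$z(h)=a+w_{\tilde z(\tilde h)}$. Clauses (a) and (b) are clear, and (c) holds
because $H$ is finite.

So $\Omega$ is covered by the translates, by finite sets, of the countably many
sets of $(F_0,i)$-good points. The claim follows from the Baire category theorem.
\end{proof}

Fix such $F_0$ and $i$. Choose a finite set $D_0$ of positions that meets every row
in $F_0$, and $t\in2^{D_0}$, such that the $(F_0,i)$-good points are dense among
the extensions of $t$. Enumerate the positions, and the regions of $X$, in
sequences of length $\omega$.

We construct increasing finite sets of positions $B_j\subset D_j$, and maps
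$\psi_j:2^{B_j}\to2^{D_j}$ with $x\subset\psi_j(x)$ and
$\psi_j(x\re B_j)\subset\psi_{j+1}(x)$. Start with $B_0=\emptyset$ and
$\psi_0(\emptyset)=t$. There are two kinds of steps.

\smallskip
\emph{A free step in row $\alpha$.} Choose a position $v\notin D_j$ in row
$\alpha$, and add it to both $B_j$ and $D_j$. Put
$\psi_{j+1}(x)=\psi_j(x\re B_j)\cup x$.

\smallskip
\emph{A step for $\tau_j\in2^{B_j}$.} Choose an $(F_0,i)$-good point
$a\supset\psi_j(\tau_j)$. Let $F$ be the set of rows that meet $D_j$. For
$x\in2^{B_j}$, let $h_x$ be the set of positions in $D_j\setminus\bar F_0$ at which
$\psi_j(x)$ differs from $a$. Apply goodness to $F$, the family of all $h_x$, and
the first $j$ regions. This gives $z$, and a number $k_j>j$ as in (c) which is
larger than those chosen before. Let $D_{j+1}\supset D_j$ be a finite set which
contains the first $j$ positions and all positions on which $c_{k_j}$ depends. Put
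$B_{j+1}=B_j$ and
\[
\psi_{j+1}(x)=\psi_j(x)\cup z(h_x)\re(D_{j+1}\setminus D_j).
\]

\smallskip
The construction proceeds in rounds. A round consists of one free step, followed by
one step for each function from the current set $B_j$ to $2$. We arrange that every
row in $X$ gets infinitely many free steps. Put $X_q=X$ and $A_q=\bigcup_jB_j$. The
$\psi_j$ determine a continuous map $\psi:2^{A_q}\to\Omega$, and we let
$f_q=f_p\circ\psi$. Then $q$ is a precondition and $q\leq p$.

To see that $q$ is a condition, we check the hypotheses of
Lemma~\ref{lem:compose}. By (a), in a step of the second kind the new values in the
rows of $F$ are those of $a$, and so they do not depend on $x$. Hence, if $D_j$
meets row $\alpha$, the non-free positions of that row depend only on $B_j$. Next,
let $Z$ be one of the first $j_0$ regions. By (b), in every step $j\geq j_0$ of the
second kind, the new values in the rows of $Z$ are determined by
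$\psi_j(x)\re Z$. By induction on $j$, it follows that
$d_q(A_p\cap\bar Z)\subset\bar Z\cup B_{j_0}$. For closed $N$, the set $N\cap X$ is
a finite union of regions by Corollary~\ref{cor:traces}. So
$d_q(A_p\cap\bar N)\setminus\bar N$ is finite, as needed.

Now consider a step $j$ of the second kind, and $x\in2^{B_j}$ which agrees with
$\tau_j$ on $B_j\cap\bar F_0$. Since $D_0$ meets all rows in $F_0$, the non-free
positions in these rows have constant values. So $\psi_j(x)$ agrees with
$\psi_j(\tau_j)$, and hence with $a$, on $D_j\cap\bar F_0$. Therefore
$\psi_j(x)\subset a+h_x$, and (a) gives $\psi_{j+1}(x)\subset z(h_x)$. Thus
$c_{k_j}$ takes the value $i$ on all extensions of $\psi_{j+1}(x)$.

For $w\in2^{\bar F_0}$, let $\Psi(w)$ be the set of all $k_j$ such that $j$ is a
step of the second kind and $w$ agrees with $\tau_j$ on $B_j\cap\bar F_0$. The map
$\Psi$ is continuous. Every round contributes an element to $\Psi(w)$, so this set
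is infinite. By the previous paragraph, $q$ forces that
$c_k(\dot g\re A_p)=i$ for all $k\in\Psi(\dot g\re\bar F_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Force with $\PP$. By Corollary~\ref{cor:proper} and Lemma~\ref{lem:cc}, all
cardinals and cofinalities are preserved. The Sacks property and $\CH$ in the
ground model give $\cof(\mathcal{N})=\aleph_1$. Work in the extension.

Let $\R$ consist of all sets $\Psi(g\re\bar F)$, where $F\subset\mu$ is finite and
$\Psi:2^{\bar F}\to\cube$ is a continuous function coded in $\V$. Then
$|\R|\leq\mu\cdot\aleph_1=\mu$, and $\R$ is reaping by Lemma~\ref{lem:reap}. So
$\rr\leq\mu$.

Each infinite $y\subset\omega$ has a name which is read, and forced to be infinite,
by a condition $p$ in the generic filter. In $\V$, the set $X_p$ is contained in a
closed set of size at most $\aleph_1$. So by Lemma~\ref{lem:split},
\begin{equation} \tag{$\dagger$}
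|\{\alpha<\mu:J_\alpha\text{ does not split }y\}|\leq\aleph_1
\quad\text{for every }y\in\cube.
\end{equation}
If $\mu\geq\aleph_2$, it follows that for any family of fewer than $\mu$ infinite
sets, some $J_\alpha$ splits all its members. Hence $\rr\geq\mu$. For
$\mu=\aleph_1$ this inequality holds in ZFC.

Finally, every real is a continuous image, coded in $\V$, of the restriction of $g$
to a countable set from $\V$. So $\cc\leq(\mu^{\aleph_0})^{\V}$. Conversely,
$\cc\geq\rr=\mu$ gives $\cc\geq\mu^{\aleph_0}$.
\end{proof}

To read off the values of $\rr_\sigma$ and $\uu$, we use a simple ZFC fact, for
which we claim no novelty.

\begin{Obs} \label{obs:cof}
If $\cf(\rr)=\omega$, then $\rr<\rr_\sigma$ and $\rr<\uu$.
\end{Obs}
\begin{proof}
Let $\R\subset\cube$ have size $\rr$, and write it as an increasing union of
families $\R_n$ of smaller size. If $x_n$ splits all members of $\R_n$, then the
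$x_n$ show that $\R$ is not $\sigma$-reaping. Suppose that $\R$ is a base of a free
ultrafilter $\U$. Recursively choose $x_n\in\U$ which splits
$b\cap\bigcap_{l<n}x_l$ for all $b\in\R_n$. Then the union of the sets
$\bigcap_{l<n}x_l\setminus x_n$ for even $n$ splits every member of $\R$, which is
impossible.
\end{proof}

\begin{Cor} \label{cor:model}
If ZFC is consistent, then so is ZFC together with
\[
\cof(\mathcal{N})=\aleph_1<\rr=\aleph_\omega<\rr_\sigma=\uu=\cc=\aleph_{\omega+1}.
\]
\end{Cor}

Balcar and Simon~\cite{BaSi} proved that $\rr$ is the least $\pi$-character of a
free ultrafilter on $\omega$. So we also obtain the analogue for $\pi$-character of
the result of Brendle and Shelah mentioned in the introduction.

\begin{Cor}
It is consistent that some free ultrafilter on $\omega$ has $\pi$-character
$\aleph_\omega$.
\end{Cor}

We end by returning to tail splitting.

\begin{Cor}
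In the model of Corollary~\ref{cor:model}, there is a tail-splitting sequence of
regular length $\kappa$ iff $\aleph_1\leq\kappa<\aleph_\omega$. Thus $\rr$ is the
supremum of these lengths, and the supremum is not attained.
\end{Cor}
\begin{proof}
Any such length is uncountable and at most $\rr$, and $\dd=\aleph_1$ yields a
tail-splitting sequence of length $\omega_1$; see~\cite[Section 5]{BR}. For
$\aleph_2\leq\kappa<\aleph_\omega$, the sequence
$\langle J_\alpha:\alpha<\kappa\rangle$ is tail-splitting by $(\dagger)$.
\end{proof}

\section{Open problems} \label{sec:problems}
Our proof of $\rr<\rr_\sigma$ depends on $\rr$ being singular. It says nothing
about small values.
\begin{Question}
Is $\rr<\rr_\sigma$ consistent with $\rr$ regular? Is $\rr=\aleph_1<\rr_\sigma$
consistent?
\end{Question}
By Observation~\ref{obs:cof}, a model in which $\uu$ has countable cofinality must
satisfy $\rr<\uu$, and ours is not such a model. We do not know the value of the
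independence number $\mathfrak{i}$ in the model of Corollary~\ref{cor:model}; it is
either $\aleph_\omega$ or $\aleph_{\omega+1}$.
\begin{Question}
Can $\uu$ or $\mathfrak{i}$ have countable cofinality?
\end{Question}
The poset $\PP$ needs $\CH$ for its chain condition, and it keeps $\dd=\aleph_1$.
\begin{Question}
Is $\aleph_1<\mathfrak{b}<\rr=\aleph_\omega$ consistent?
\end{Question}
Lastly, the Kurepa family was used only in Section~\ref{sec:closed}.
\begin{Question}
Does every model of GCH have a cardinal preserving extension in which
$\rr=\aleph_\omega$?
\end{Question}

\end{document}
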